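\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Rm}[Thm]{Remark}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\P{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\NN{{\mathfrak N}}
\def\cF{{\mathcal F}}
\def\cI{{\mathcal I}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cW{{\mathcal W}}
\def\cX{{\mathcal X}}
\def\cZ{{\mathcal Z}}
\def\alg{{\mathrm{alg}}}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Algebraic models with prescribed algebraic cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed connected smooth manifold is diffeomorphic to a nonsingular real algebraic set whose only algebraic mod $2$ cohomology classes are those generated by the Stiefel--Whitney classes and the class of a point. More generally, the algebraic classes can be prescribed, in all codimensions at once, to be those generated by these together with any given vector bundles and submanifolds.
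\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $M$ be a closed connected smooth manifold. By the theorem of Nash and Tognoli (\cite{n}, \cite{t}), $M$ is diffeomorphic to a nonsingular real algebraic set $X$, called an {\it algebraic model} of $M$. The algebraic subsets of $X$ span a subring $H^*_\alg(X)$ of $H^*(M;\Z/2)$, and this subring depends on the model. It always contains the Stiefel--Whitney classes of $M$ and the class of a point, and many other classes can be put into it by approximation. Keeping classes out of it is much harder. The problem of prescribing $H^*_\alg(X)$, which goes back to Bochnak and Kucharz \cite{bk1}, has been solved for general $M$ only in the lowest codimensions.

In this paper we prescribe $H^*_\alg(X)$ in all codimensions. We prove that {\it every $M$ has a model for which $H^*_\alg(X)$ is generated by the Stiefel--Whitney classes and the class of a point}. So these are the only classes which are algebraic on every model. For example, a parallelizable manifold has a model in which every algebraic subset of positive dimension and codimension is null homologous mod $2$. We prove the same for the larger rings obtained by adding the classes which come from any given vector bundles and submanifolds (Theorem \ref{exact}). Both statements follow from a general upper bound for $H^*_\alg(X)$, given in Theorem \ref{main}.

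\section{Preliminaries}

A {\em closed} manifold is compact and has no boundary. Coefficients are in $\F=\Z/2$ unless others are shown. We identify the cohomology of a manifold with that of its models.

If $X$ is a compact nonsingular real algebraic set, $H^*_\alg(X)$ is spanned by the Poincar\'e duals of the fundamental classes of its algebraic subsets. It is a ring, it is preserved by the pullbacks and Gysin maps of regular maps, and it contains the Stiefel--Whitney classes of algebraic vector bundles (\cite{ak2}, \cite{bcr}). A class in the unoriented bordism group $\NN_*(Y)$ of a real algebraic set $Y$ is {\it algebraic} if it is represented by a regular map from a compact nonsingular real algebraic set. We need the following relative form of the Nash--Tognoli theorem, due to Akbulut and King (Theorem 2.8.4 of \cite{ak2}).

\begin{Thm}\label{nt}
Let $f\colon\Sigma\to Y$ be a smooth map from a closed manifold to a nonsingular real algebraic set, with algebraic bordism class. Let $Z\subset\Sigma$ be a closed submanifold with trivial normal bundle, possibly empty. Suppose $Z$ has the structure of a nonsingular real algebraic set for which $f|Z$ is regular. Then there are an algebraic model of $\Sigma$, containing $Z$ as an algebraic subset with its given structure, and a regular map from this model to $Y$ which equals $f$ on $Z$ and is as $C^\infty$ close to $f$ as we like.
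\end{Thm}

To put this in the form of \cite{ak2}, imbed $\Sigma$ in a Euclidean space so that near $Z$ it coincides with the product of $Z$ and a linear space.

Theorems of this kind make the classes of submanifolds and of vector bundles algebraic on a suitable model (\cite{ak1}, \cite{bt}). On the other hand, some classes are algebraic on no model (\cite{bd}, \cite{b}). Concerning the exact value of $H^k_\alg$, the case $k=1$ was treated in \cite{bk1}, and the case $k=2$ for orientable manifolds of dimension at least $5$ in \cite{bk2}. The papers \cite{k1}, \cite{k3} and \cite{kk} continue this work; the last contains a solution in codimension $2$ and partial results in codimensions $3$ and $4$. Certain classes of higher codimension were excluded in \cite{k2}, by pairing them with cycles algebraically equivalent to zero. Lefschetz type arguments on the complexification of $X$ do not reach beyond the middle codimension. We will use such an argument on a space of equations for $X$ instead.

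By a {\it variety} we mean a reduced separated scheme of finite type over $\R$. For a variety $V$ we write $H^*(V)$ for \'etale cohomology. This is the equivariant cohomology of $V(\C)$ under $G={\rm Gal}(\C/\R)$ (\cite{cx}; see \cite{bw} for its use with real cycles). We have $H^*(\Spec\R)=\F[\omega]$ with $\deg\omega=1$, and there are restriction maps
$$H^N(V)\to H^N_G(V(\R))=\bigoplus_i H^i(V(\R))\,\omega^{N-i}.$$
These are isomorphisms for $N>2\dim V$, because the relative groups are those of the pair $(V(\C)/G,V(\R))$. For such $N$ and for $v\in H^d(V(\R))$, we let $\tilde v\in H^N(V)$ be the class which restricts to $\omega^{N-d}v$.

Now let $M$ be closed and connected of dimension $n$, and let $f\colon M\to Y$ be a map to a compact manifold. Define
$$A(f)=\text{the subring of $H^*(M)$ generated by $f^*H^*(Y)$, the $w_i(M)$, and $H^n(M)$},$$
and let $A(f)^\perp$ be its annihilator under the intersection pairing. The total square $\Sq$ is an automorphism of $A(f)$, and the total Wu class $u$ lies in $A(f)$. So for $a\in A(f)$ and $v\in A(f)^\perp$ we get
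$$\langle a\Sq v,[M]\rangle=\langle u\,(\Sq^{-1}a)\,v,[M]\rangle=0.$$
Hence $A(f)^\perp$ is stable under the Steenrod algebra. We view a class of degree $d$ as a map to $K_d=K(\F,d)$, and write $[M,f,v]$ for the resulting element of $\NN_n(Y\times K_d)$.

\begin{Lem}\label{sum}
Let $v\in A(f)^\perp$ have degree $d>0$. Then there are a closed $n$-manifold $M'$, a map $f'\colon M'\to Y$, and classes $x,y\in H^d(M')$ such that
$$[M',f',x+y]=[M,f,v],\qquad [M',f',x]=[M',f',y]=[M,f,0].$$
\end{Lem}

\begin{proof}
Let $I$ be the augmentation ideal of the Pontryagin ring $H_*(K_d)$. Any homogeneous element of $I$ is represented by a pair $(P,x)$ in which $P$ bounds, since we can add $(P,0)$ to any representative. Choose a homogeneous basis of $H_*(K_d)$ consisting of $1$, a basis of $I^2$ made of products, and further elements $q_\alpha\in I$. Represent $1$ by a point and $q_\alpha$ by a pair $(P_\alpha,x_\alpha)$ with $P_\alpha$ bounding. Represent the products by pairs $(P'_\gamma\times P''_\gamma,\ x'_\gamma+x''_\gamma)$ with $P'_\gamma$ and $P''_\gamma$ bounding. These pairs are a basis of $\NN_*(Y\times K_d)$ over $\NN_*(Y)$, by \cite{cf}. So
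$$[M,f,v]=[M,f,0]+\sum_\alpha z_\alpha\,[P_\alpha,x_\alpha]+\sum_\gamma z_\gamma\,[P'_\gamma\times P''_\gamma,\ x'_\gamma+x''_\gamma]$$
with $z_\alpha,z_\gamma\in\NN_*(Y)$. The first term is identified by forgetting $v$.

We claim that all $z_\alpha$ vanish. If not, take $z_\alpha\neq0$ with $q_\alpha$ of maximal degree, and let $p\in H^*(K_d)$ be the element of the dual basis corresponding to $q_\alpha$. It annihilates $1$ and $I^2$, so it is primitive. The ring $H^*(K_d)$ is polynomial on primitive generators, which are Steenrod operations on the fundamental class \cite{s}. Its primitives are spanned by the $2^r$-th powers of these generators. Therefore $p(v)\in A(f)^\perp$.

Let $a$ be a product of Stiefel--Whitney classes and a class from $Y$, and evaluate the characteristic number $a\cdot p$ on the equation above. The left side and the first term give $0$. The terms indexed by $\gamma$ give $0$, because $p(x'+x'')=p(x')+p(x'')$ and both factors bound. By maximality, the remaining terms give the number $a$ of $z_\alpha$. So all characteristic numbers of $z_\alpha$ vanish, and $z_\alpha=0$ by \cite{cf}. This proves the claim.

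Let $M'$ be the disjoint union of $M$ and the manifolds $z_\gamma\times P'_\gamma\times P''_\gamma$. Put $x=y=0$ on $M$, and $x=x'_\gamma$, $y=x''_\gamma$ on the other pieces. These pieces bound once we forget either $x$ or $y$.
\end{proof}

The next lemma shows that classes like $x$ and $y$ extend to the complexification of a suitable model without any factor of $\omega$.

\begin{Lem}\label{extend}
Let $Y$ be a compact nonsingular real algebraic set and $d>0$. Suppose that $[M',f',x]=[M,f,0]$ in $\NN_n(Y\times K_d)$, and that $[M,f]$ is algebraic. Then $M'$ has a model $Z$, on which $f'$ is homotopic to a regular map, with the following property. On any smooth projective variety $D$ with real locus $Z$ there is a class $\nu\in H^d(D)$ which restricts to $x$ in $H^d_G(Z)$.
\end{Lem}

\begin{proof}
The given bordism maps into a finite simplicial complex $L\subset K_d$. Let $\iota\in H^d(L)$ be the restriction of the fundamental class. Realize $L$ in the standard simplex of $\R^m$, and let $\Delta\subset{\mathbb A}^m$ be the union of the affine spans of its simplices. Then $L\subset\Delta(\C)$ is an equivariant homotopy equivalence, so $\iota$ defines a class in $H^d(\Delta)$. The henselization of an affine scheme along a closed subscheme has the same cohomology as that subscheme \cite{g}. Hence $\iota$ extends to an \'etale neighborhood of $\Delta$. This gives a smooth variety $V_0$ with $L\subset V_0(\R)$, and a class $\nu_0\in H^d(V_0)$ which restricts to $\iota$ on $L$.

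We remove the ramification of $\nu_0$ by Kummer covers. Suppose we have a smooth variety $V_r$ with $L\subset V_r(\R)$, and a smooth projective compactification $j_r\colon V_r\to\bar V_r$ whose boundary has simple normal crossings. Let $p$ be a closed point of a boundary component $R$. Choose an affine open set containing $p$ and $\bar V_r(\R)$, and generators $g_1,g_2,\dots$ for the ideal of $R$ there, with $g_1$ a local equation at $p$. For small $\epsilon>0$, the function $\epsilon g_1+\sum g_i^2$ is a local equation for $R$ at $p$ and is positive on $L$. Finitely many such functions $\phi_a$ provide local equations for all boundary components at all their points.

Let $V_{r+1}$ be the cover $\{z_a^2=\phi_a\}$ of the open subset of $V_r$ where all $\phi_a$ are regular and invertible. Lift $L$ by taking positive roots. By \cite{h} we can choose $\bar V_{r+1}$ as above, with a morphism to $\bar V_r$. The stalks of $\bigoplus_q R^qj_{r*}\F$ are generated as rings by the Kummer classes of the local equations, and these become squares on $V_{r+1}$. So the pullback map from $Rj_{r*}\F$ to $Rj_{r+1\,*}\F$ vanishes on cohomology sheaves of positive degree. A composite of $d$ such maps vanishes on the truncations $\tau_{[1,d]}$. Hence the pullback of $\nu_0$ to $V_d$ extends to a class $\bar\nu\in H^d(\bar V_d)$.

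The map $(f',x)\colon M'\to Y\times L\subset Y\times\bar V_d(\R)$ is bordant to $(f,{\rm const})$. By Theorem \ref{nt} it is homotopic to a regular map on some model $Z$. Given $D$, let $D_0$ be the union of its components with real points. We obtain a rational map from $D_0$ to $\bar V_d$ which is defined near $Z$. Resolve it by a birational morphism $D'\to D_0$ which is an isomorphism near $Z$. Take for $\nu$ the Gysin image of the pullback of $\bar\nu$ to $D'$.
\end{proof}

\section{Cycles in families}

In this section $T$ is a smooth projective geometrically irreducible variety. Sheaves are constructible \'etale sheaves of $\F$-vector spaces and complexes are bounded, except when we take resolutions. For a locally closed set $W$, we write $\cF_W$ for the restriction of $\cF$ to $W$ extended by zero. We write $\sigma_{\geq m}$ for the subcomplex of terms of degree at least $m$.

A {\it family of $d$-cycles} is a closed subscheme $\cZ\subset T\times S$ which is flat over a projective $\R$-scheme $S$, with fibers of dimension $d$. Let $\pi\colon\cZ\to S$ and $q\colon\cZ\to T$ be the projections. For a sheaf $\cF$ on $\cZ$ put
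$$E(\cF)=R^{2d}\pi_*\cF ,$$
and apply $E$ to complexes term by term. The higher direct images vanish above degree $2d$. So truncating the Godement resolution of each term of a complex $\cK$ gives a morphism $R\pi_*\cK\to E(\cK)[-2d]$, and hence a map
$$\textstyle\int\colon H^m(\cZ,\cK)\to H^{m-2d}(S,E(\cK)).$$
It is natural for maps of complexes, and commutes with restriction to closed subschemes of $S$.

If the terms of a complex $C$ come from $\Spec\R$, we also have the trace map $E(C)\to C$, which commutes with base change (Expos\'e XVIII, 2.9 of \cite{sga}). We denote the composite of $\int$ and the trace by
$$\Tr\colon H^m(\cZ,C)\to H^{m-2d}(S,C).$$
Suppose $S=\Spec\R$, and $\cZ$ is the Zariski closure of an irreducible $d$-dimensional algebraic subset $Z\subset T(\R)$. Then for $v\in H^d(T(\R))$ and $N>2\dim T$,
\begin{equation}\label{point}
\Tr(\tilde v)=\langle v,[Z]\rangle\,\omega^{N-2d}.
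\end{equation}
To see this, replace $\cZ$ by a resolution. The equivariant Euler class of the normal bundle of $\cZ(\R)$ in $\cZ(\C)$ is $\sum w_i\,\omega^{d-i}$, and $v$ has top degree on $\cZ(\R)$. So the Gysin image of $\omega^{N-2d}v$ restricts to $\omega^{N-d}v$, and therefore equals $\tilde v$. Integrating it gives (\ref{point}).

Say that a sheaf is {\it split along} an irreducible complex subvariety if it is constant on a dense Zariski open subset of that subvariety. A sheaf on $\cZ$ is {\it split} if it is split along every $d$-dimensional component of every complex fiber of $\pi$. Subquotients and finite sums of split sheaves are split. If $\cF$ is split, the stalk of $E(\cF)$ at a complex point is the sum of the generic stalks of $\cF$ on the $d$-dimensional components of the fiber. Thus {\it $E$ is exact on split sheaves}.

\begin{Lem}\label{efface}
Let $\cK$ be a complex on $T$ and let $\xi\in H^m(T,\cK)$.

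{\rm (a)} There is an injective quasi-isomorphism of complexes $\cK\to\cK'$ such that $\xi$ comes from $H^m(T,\sigma_{\geq m}\cK')$.

{\rm (b)} Let $\cZ$ be a family of $d$-cycles with $d>0$, and let $\cW\subset\cZ$ be closed. If the terms of $(q^*\cK')_\cW$ are split, then $\int\xi=0$ in $H^{m-2d}(S,E((q^*\cK)_\cW))$.
\end{Lem}

\begin{proof}
Imbed $\cK$ in a bounded below injective resolution $\cI$, and represent $\xi$ by a global section of $\cI^m$ which is a cocycle. Its image generates a constructible sheaf of cocycles in the acyclic complex $\cI/\cK$. Every sheaf is the filtered union of its constructible subsheaves. So this sheaf of cocycles is the image of a constructible subsheaf in degree $m-1$. The cocycles in that subsheaf are the image of a constructible subsheaf in degree $m-2$, and so on. We get an acyclic constructible subcomplex of $\cI/\cK$. Its preimage $\cK'$ in $\cI$ satisfies (a).

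In (b), exactness of $E$ shows that $E((q^*\cK)_\cW)\to E((q^*\cK')_\cW)$ is a quasi-isomorphism. The image of $\int\xi$ comes from the hypercohomology in degree $m-2d$ of a complex concentrated in degrees at least $m$. So it is zero.
\end{proof}

We now find hypersurfaces on which given sheaves are split. The idea of degenerating a hypersurface to the image of a cover, and bounding the degrees of its multiple loci, is due to Koll\'ar \cite{ko}. If $\rho\colon\hat T\to T$ is a finite cover of degree $\delta$ and $H$ is a line bundle on $T$, the norm
$$\Nm\colon H^0(\hat T,\rho^*H)\to H^0(T,H^\delta)$$
is a homogeneous polynomial map of degree $\delta$. The zero set of $\Nm(g)$ is the image of the zero set of $g$.

\begin{Lem}\label{norm}
Let $\Phi$ be a finite set of sheaves on $T$ and let $s\geq0$. There is a finite cover $\rho\colon\hat T\to T$ of even degree with the following property. Let $H$ be a line bundle such that $\rho_*\cO\otimes H$ is globally generated and has more than $s$ independent sections. Then there is a real subspace $\Lambda\subset H^0(\hat T,\rho^*H)$ of dimension $s+1$ such that, for every nonzero $g\in\Lambda\otimes\C$, the sheaves of $\Phi$ are split along every irreducible complex subvariety on which $\Nm(g)$ vanishes.
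\end{Lem}

\begin{proof}
Put $\beta=\dim T+s$. Let $V\subset T_\C$ be an irreducible subvariety. The absolute Galois group of $\C(V)$ is torsion free, by the Artin--Schreier theorem. Let $\Gamma_1$ be the open normal subgroup which acts trivially on the generic stalks of $\Phi$ along $V$. The set $\{\gamma^{\beta!}:\gamma\notin\Gamma_1\}$ is compact and does not contain $1$, so it misses some open normal subgroup of the Galois group contained in $\Gamma_1$. After shrinking $V$, we therefore get a Galois \'etale cover $\hat V\to V$ which makes the sheaves of $\Phi$ constant, and such that every subgroup of order at most $\beta$ of its Galois group acts trivially on their stalks.

Shrinking again, we may suppose that $V$ is closed in an affine open set $\Omega\subset T_\C$, and that $\hat V$ is defined by the restriction of a monic polynomial with coefficients in $\cO(\Omega)$. By noetherian induction, $T_\C$ is a disjoint union of finitely many such $V$. Let $\hat T$ be the normalization of $T$ in a finite Galois extension of $\R(T)$ which contains $\sqrt{-1}$ and the roots of all these polynomials. Its degree is even. The residue field of any point of $\hat T_\C$ lying over $V$ contains a root of the corresponding polynomial, so it splits $\hat V$.

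Now let $H$ be as in the statement. Complex sections of $\rho^*H$ take arbitrary values on each fiber of $\hat T_\C\to T_\C$. So those with more than $\beta$ zeros in some fiber form a cone of codimension at least $\beta+1-\dim T=s+1$. Choose $\Lambda$ general, so that $\Lambda\otimes\C$ meets this cone at most in $0$.

Let $g\in\Lambda\otimes\C$ be nonzero, and let $R$ be an irreducible subvariety on which $\Nm(g)$ vanishes. Then $R$ is the image of an irreducible $\hat R\subset\{g=0\}$, and $\hat R\to R$ has degree at most $\beta$. The generic point of $R$ lies in some stratum $V$, and $\hat V$ splits over $\C(\hat R)$. So the monodromy group of $\hat V$ over $\C(R)$ has order at most $\beta$. It therefore acts trivially on the stalks of $\Phi$.
\end{proof}

The last lemma is a variant of the Lefschetz theorem for quasi-projective varieties (cf.\ \cite{fl}), proved in the usual way from Artin's vanishing theorem.

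\begin{Lem}\label{lef}
Let $B=B_1\times B_2$ be a product of real projective spaces, and let $L_i\subset B_i$ be real linear subspaces of dimension $s$. Let $p\colon U\to B$ be a smooth morphism from an irreducible variety, let $C$ be a complex on $\Spec\R$ in nonnegative degrees, and put $\cP=Rp_*C$. Then for $m\leq s$ the restriction maps
$$H^m(B,\cP)\to H^m(L_1\times B_2,\cP)\to H^m(L_1\times L_2,\cP)$$
are injective.
\end{Lem}

\begin{proof}
Put $O_i=B_i-L_i$. We must show that $H^m_c(O_1\times B_2,\cP)$ and $H^m_c(L_1\times O_2,\cP)$ vanish for $m\leq s$. By the Hochschild--Serre spectral sequence, it is enough to do this over $\C$ with $C=\F$.

Let $b_i=\dim B_i$ and $b=b_1+b_2$. The Verdier dual of $\cP$ is $Rp_!\F[2\dim U]$, whose cohomology sheaves lie in degrees at most $-2b$. So if constructible sheaves on an open set $O\subset B$ have no cohomology above degree $c$, then $H^m_c(O,\cP)=0$ for $m<2b-c$.

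Now $B_i$ is covered by $b_i+1$ affine open sets, and $O_i$ by $b_i-s$ of them. Constructible sheaves on an affine variety have no cohomology above its dimension (Expos\'e XIV of \cite{sga}). Using the \v Cech complexes of both factors, we can take $c=2b-s-1$ for $O_1\times B_2$ and for $B_1\times O_2$, and $c=2b-2s-2$ for $O_1\times O_2$. This gives the first vanishing. The second follows from the exact sequence
$$H^m_c(B_1\times O_2,\cP)\to H^m_c(L_1\times O_2,\cP)\to H^{m+1}_c(O_1\times O_2,\cP).$$
\end{proof}

\section{Models with few algebraic cycles}

Our models will be very general members of a family. One would like to specialize a cycle on such a member to a degenerate member, where it can be analyzed. But the cycle spreads out only over a cover of the parameter space, and the real points of this cover may all lie over a small open set. We get around this by specializing to a whole linear space of degenerate members. Lemma \ref{lef} shows that a characteristic class of the family of cycles survives over this linear space, whether or not there are real points above it.

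\begin{Thm}\label{main}
Let $M$ be a closed connected smooth manifold, and let $f\colon M\to Y$ be a smooth map to a compact nonsingular real algebraic set. Suppose the bordism class of $f$ is algebraic. Then $M$ has an algebraic model $X$ on which $f$ is homotopic to a regular map, and for which $H^*_\alg(X)\subset A(f)$.
\end{Thm}

\begin{proof}
Let $n=\dim M$, and let $v_1,\dots,v_k$ be a homogeneous basis of $A(f)^\perp$. The degrees $d_j$ of these classes satisfy $0<d_j<n$. If $k=0$ we are done by Theorem \ref{nt}, so assume $k>0$. By Poincar\'e duality, it is enough to find $X$ such that
\begin{equation}\label{goal}
\langle v_j,[Z]\rangle=0\quad\text{for every irreducible algebraic $Z\subset X$ of dimension $d_j$.}
\end{equation}

\medskip\noindent{\it Step 1. An ambient manifold.}
All maps to $Y$ in this step are taken into the connected component containing $f(M)$, and are denoted by $f$. Put ${\bf v}=(v_1,\dots,v_k)$ and $K=\prod K_{d_j}$.

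Apply Lemma \ref{sum} to $v_j$, obtaining $(M',f,x,y)$, and let $M_j=M'\sqcup M\sqcup M$. Define classes $x_j,y_j$ on $M_j$ to be $x,y$ on $M'$, and $v_j,0$ on both copies of $M$. Define $v_j=x_j+y_j$ on $M_j$. For $l\neq j$, define $v_l$ on $M_j$ to be the given class on the first copy of $M$ and zero elsewhere. Then
$$[M_j,f,{\bf v}]=[M,f,{\bf v}],\qquad [M_j,f,x_j]=[M_j,f,y_j]=[M,f,0].$$
Indeed, in the first equation $M'$ cancels the second copy of $M$. In the others the two copies cancel each other.

Let $W_j$ be a connected bordism from $M$ to $M_j$ over $Y\times K$. Attach each $W_j\times[0,1]$ to $M\times D^2$, by gluing $M\times[0,1]$ to the product of $M$ and an arc of $\partial D^2$, the $k$ arcs being disjoint. Let $\Sigma_0$ be the boundary of the result. It is a connected closed manifold which carries $f$ and ${\bf v}$, and it bounds over $Y$. It consists of the doubles of the $W_j$ along $M_j$, joined cyclically along copies of $M$. So there is a smooth map $t_1\colon\Sigma_0\to\R\P^1$ with regular values $p_0,p_1,\dots,p_k$ whose fibers are $M,M_1,\dots,M_k$.

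Let $\Sigma=\Sigma_0\times\R\P^1$, with second projection $t_2$, and pick distinct points $q_0,q_1,q_2\in\R\P^1$. Give
$$Z_{j1}=M_j\times q_1\qquad\text{and}\qquad Z_{j2}=M_j\times q_2$$
the algebraic structures provided by Lemma \ref{extend} for $x_j$ and for $y_j$ respectively. After a homotopy, $f$ is regular on all the $Z_{ji}$.

A class in $\NN_{n+1}(Y\times\R\P^1)$ is determined by its image in $\NN_{n+1}(Y)$ and by the class of a regular fiber over $\R\P^1$. Hence $(\Sigma,f,t_1,t_2)$ is bordant to $M\times\R\P^1\times\R\P^1$, and its class is algebraic. By Theorem \ref{nt}, we may assume that $\Sigma$ is a nonsingular real algebraic set containing the $Z_{ji}$, and that $f,t_1,t_2$ are regular.

The approximation moves the regular fibers considered above only by small isotopies, and $Z_{ji}$ is still the fiber of $(t_1,t_2)$ over $(p_j,q_i)$. We have classes $x_j,y_j$ on $t_1^{-1}(p_j)\cong M_j\times\R\P^1$ whose sum is the restriction of $v_j$. The fiber over $(p_0,q_0)$ is a copy of $M$, on which $f$ and ${\bf v}$ are the given ones up to homotopy.

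\medskip\noindent{\it Step 2. Its complexification.}
Let $T$ be a smooth projective geometrically irreducible variety with $T(\R)=\Sigma$, on which $t_1$ and $t_2$ are morphisms to $\P^1$. For $1\leq j\leq k$ and $i=1,2$, write the fibers as divisors
$$t_1^*(p_j)=P_j+J_j,\qquad t_2^*(q_i)=Q_i+J'_i .$$
Here $P_j$ and $Q_i$ are the unions of the components with real points. They occur with multiplicity one, and $J_j,J'_i$ have no real points. Near the real points the $P_j$ and $Q_i$ are smooth and transverse. After blowing up centers without real points \cite{h}, we may assume that they are smooth and transverse everywhere. Put
$$J^j=\sum_{l\neq j}J_l,\qquad D_j=P_j\cup J^j,\qquad D'_i=Q_i\cup J'_{3-i},\qquad D_{ji}=D_j\cap D'_i .$$
Different fibers are disjoint. So $D_{ji}$ is the disjoint union of the smooth variety $P_j\cap Q_i$, whose real locus is $Z_{ji}$, and a closed set without real points.

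Fix $N>2\dim T$. We have classes $\tilde v_j\in H^N(T)$ and $\tilde x_j,\tilde y_j\in H^N(D_j)$, with $\tilde v_j|D_j=\tilde x_j+\tilde y_j$. By Lemma \ref{extend}, some class $\nu\in H^{d_j}(D_{j1})$ restricts to $x_j$ on the real locus. Then $\tilde x_j|D_{j1}=\omega^{N-d_j}\nu$, since both sides agree on the real locus. The same holds for $\tilde y_j$ on $D_{j2}$. Thus
\begin{equation}\label{div}
\tilde x_j|D_{j1}\ \text{ and }\ \tilde y_j|D_{j2}\ \text{ are divisible by }\omega^{N-d_j}.
\end{equation}

\medskip\noindent{\it Step 3. The sheaves to be split.}
Fix $j$, and put $d=d_j$ and $e=N-2d$. Let $C$ be the complex
$$\F[G]\to\F[G]\to\dots\to\F[G]$$
on $\Spec\R$ in degrees $0,\dots,e$, whose differentials are multiplication by the sum of the two elements of $G$. It has cohomology $\F$ in degrees $0$ and $e$, and it represents the extension class $\omega^{e+1}$. So for any variety $V$, the kernel of $H^*(V)\to H^*(V,C)$ consists of the multiples of $\omega^{e+1}$. From now on we take $\tilde v_j,\tilde x_j,\tilde y_j$ with coefficients in $C$. Since $N-d\geq e+1$, (\ref{div}) says that $\tilde x_j$ vanishes on $D_{j1}$ and $\tilde y_j$ vanishes on $D_{j2}$.

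The classes $\tilde x_j$ and $\tilde y_j$ need not extend to $T$, so we enlarge the coefficients. Let $O=T-D_j$, and apply Lemma \ref{efface}(a) to the coboundary $\partial\tilde x_j\in H^{N+1}(T,C_O)$. This gives $C_O\to\cI'$. Put $\cI=\cI'/\sigma_{\geq N+1}\cI'$. Then $C_O\to\cI$ is injective, $\cI/C_O$ has cohomology only in degree $N$, and $\partial\tilde x_j$ maps to zero in $H^{N+1}(T,\cI)$. Form the pushout
$$\cK=(C\oplus\cI)/C_O .$$
It contains $C$, and it fits in an exact sequence $0\to\cI\to\cK\to C_{D_j}\to0$. So $\tilde x_j$ lifts to a class $\xi_1\in H^N(T,\cK)$. Then $\xi_2=\tilde v_j-\xi_1$ is a lift of $\tilde y_j$.

For $i=1,2$, let $\cK_i$ be the kernel of the surjection $\cK\to C_{D_{ji}}$. By the vanishing just noted, $\xi_i$ comes from a class $\eta_i\in H^N(T,\cK_i)$. Apply Lemma \ref{efface}(a) to $\eta_i$, obtaining $\cK_i\to\cK'_i$. Let $\Phi$ be the set of all terms of the complexes $\cI,\cK'_1,\cK'_2$, for all $j$.

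\medskip\noindent{\it Step 4. The equations.}
Apply Lemma \ref{norm} to $\Phi$ with $s=N$, and let $\delta$ be the degree of the cover. Take $H$ so ample that the lemma applies to all the bundles $H(-J^j)$ and $H(-J'_{3-i})$. It gives subspaces $\Lambda_j$ and $\Lambda'_i$ respectively. With $J=\sum J_l$ and $J'=J'_1+J'_2$, we also require $H(-J)$ and $H(-J')$ to be globally generated. Put
$$\cL_1=t_1^*\cO(1)\otimes H^\delta(-J),\qquad \cL_2=t_2^*\cO(1)\otimes H^\delta(-J').$$
For every $j$ we have
$$\cL_1\cong\cO\big(P_j+(\delta-1)J^j\big)\otimes H(-J^j)^\delta .$$
Let $c_j$ be the canonical section of the first factor; its zero set is $D_j$. For $g_j\in\Lambda_j$, the product $c_j\Nm(g_j)$ is a section of $\cL_1$. We also have
$$\cL_1\cong t_1^*\cO(1)\otimes\cO((\delta-1)J)\otimes H(-J)^\delta .$$
As $\delta$ is even, the sum of the $\delta$-th powers of generating sections of $H(-J)$ has no real zeros. So $\cL_1$ has a section $h_1$ whose restriction to $\Sigma$ vanishes transversely and exactly on $t_1^{-1}(p_0)$. In the same way we get $c'_i$, with zero set $D'_i$, and a section $h_2$ of $\cL_2$ whose restriction to $\Sigma$ vanishes transversely and exactly on $t_2^{-1}(q_0)$.

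Let $B_1$ and $B_2$ be the projective spaces of lines in $\R\oplus\bigoplus_j\Lambda_j$ and in $\R\oplus\Lambda'_1\oplus\Lambda'_2$. They contain the linear subspaces $L_j=\P(\Lambda_j)$ and $L'_i=\P(\Lambda'_i)$ of dimension $N$. Put $B=B_1\times B_2$, and define $\cX\subset T\times B$ by the bihomogeneous equations
\begin{equation}\label{eq}
u^\delta h_1+\sum_jc_j\Nm(g_j)=0,\qquad u'^{\,\delta}h_2+\sum_ic'_i\Nm(g'_i)=0 .
\end{equation}
Let $b\in B(\R)$ be near the point where all $g_j$ and $g'_i$ vanish. Then the fiber $\cX_b$ is smooth of dimension $n$ at its real points, and $\cX_b(\R)$ is isotopic in $\Sigma$ to the copy of $M$ over $(p_0,q_0)$. So $X=\cX_b(\R)$ is a model of $M$ on which $f$ is regular.

The relative Hilbert scheme of $\cX\to B$ is a countable union of schemes projective over $B$. By generic smoothness, we can partition it into countably many irreducible locally closed subvarieties, each of which is either smooth over $B$ or has image contained in a proper subvariety of $B$. Choose $b$ as above, outside all these proper subvarieties. We will show that $X$ satisfies (\ref{goal}).

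\medskip\noindent{\it Step 5. The cycles on $X$.}
Let $Z\subset X$ be irreducible of dimension $d=d_j$, and keep the notation of Step 3. The Zariski closure of $Z$ in $\cX_b$ defines a real point of a stratum $U$ of the Hilbert scheme, and $U$ is smooth over $B$. Let $S$ be the closure of $U$, with its projective morphism $p\colon S\to B$. Let $\cZ\subset T\times S$ be the universal family of $d$-cycles, and put
$$\alpha=\Tr(q^*\tilde v_j)\in H^e(S,C).$$
By (\ref{point}), the value of $\alpha$ at our real point is $\langle v_j,[Z]\rangle\,\omega^e$. Since $\omega^e\neq0$ in $H^e(\Spec\R,C)$, it is enough to prove that $\alpha|U=0$.

First restrict the family to $S_0=p^{-1}(L_j\times B_2)$. There the first equation in (\ref{eq}) reads $c_j\Nm(g_j)=0$. So the restricted family is the union of $q^{-1}(D_j)$ and the zero set $\cW$ of $\Nm(g_j)$. In particular $q^*C_O$ is supported in $\cW$, and we can form the pushout
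$$\cN=\big(C\oplus(q^*\cI)_\cW\big)/q^*C_O .$$
There is a natural map $q^*\cK\to\cN$ which is the identity on $C$.

The terms of $(q^*\cI)_\cW$ are split. Indeed, they are split along the components of fibers contained in $\cW$ by Lemma \ref{norm}, and they are generically zero on the other components. So the terms of $\cN$ are split. The quotient $\cN/C=(q^*(\cI/C_O))_\cW$ has cohomology only in degree $N$, and $N>e$. By exactness of $E$, the map
\begin{equation}\label{iso}
H^e(S_0,E(C))\to H^e(S_0,E(\cN))
\end{equation}
is an isomorphism. Map $\xi_i$ to cohomology with coefficients in $\cN$, apply $\int$, then the inverse of (\ref{iso}), and then the trace. This gives classes $\alpha_i\in H^e(S_0,C)$. Since $\xi_1+\xi_2=\tilde v_j$, we have
\begin{equation}\label{add}
\alpha|S_0=\alpha_1+\alpha_2 .
\end{equation}
The whole construction, including the isomorphism (\ref{iso}), commutes with restriction to closed subschemes of $S_0$.

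Next restrict to $S_i=p^{-1}(L_j\times L'_i)$, for $i=1,2$. There the second equation reads $c'_i\Nm(g'_i)=0$. Let $\cW_i$ be the zero set of $\Nm(g_j)\Nm(g'_i)$ in the family over $S_i$. A point of this family outside $\cW_i$ is mapped by $q$ into $D_{ji}$. At such a point $\cN$ equals $C$, and the map $q^*\cK\to\cN$ is the projection to $C_{D_{ji}}$, which kills $\cK_i$. Hence $q^*\cK_i\to\cN$ factors through $(q^*\cK_i)_{\cW_i}$. By Lemma \ref{norm}, the terms of $(q^*\cK'_i)_{\cW_i}$ are split. Applying Lemma \ref{efface}(b) to $\eta_i$, we get
\begin{equation}\label{zero}
\alpha_i|S_i=0 .
\end{equation}

Finally put $\cP=R(p|U)_*C$. Restriction to $U$ gives a morphism $Rp_*C\to\cP$. By proper base change, it induces compatible maps $H^e(p^{-1}(L),C)\to H^e(L,\cP)$ for all closed $L\subset B$. We now use Lemma \ref{lef}, which applies since $e\leq N$. By (\ref{zero}), the image of $\alpha_i$ in $H^e(L_j\times L'_i,\cP)$ is zero. So its image in $H^e(L_j\times B_2,\cP)$ is zero. By (\ref{add}), the image of $\alpha$ in this last group is zero too. Using Lemma \ref{lef} once more, $\alpha$ maps to zero in
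$$H^e(B,\cP)=H^e(U,C).$$
This proves (\ref{goal}).
\end{proof}

\begin{Thm}\label{exact}
Let $M$ be a closed connected smooth $n$-manifold. Take any finite collection of real vector bundles on $M$ and any finite collection of closed submanifolds of $M$, either possibly empty. Let $A\subset H^*(M)$ be the subring generated by
\begin{itemize}
\item[(i)] the Stiefel--Whitney classes of $M$, and $H^n(M)$;
\item[(ii)] the Stiefel--Whitney classes of the given bundles;
\item[(iii)] the Gysin images in $H^*(M)$ of all polynomials in the Stiefel--Whitney classes of the normal bundles of the given submanifolds.
\end{itemize}
Then $M$ has an algebraic model $X$ with $H^*_\alg(X)=A$. In particular, $M$ has a model for which $H^*_\alg(X)$ is generated by the classes {\rm (i)}.
\end{Thm}

\begin{proof}
Classify the bundles by a map $\gamma\colon M\to Y_1$, where $Y_1$ is a product of Grassmannians. All cohomology classes and all bordism classes of $Y_1$ are algebraic \cite{ak2}. The Pontryagin--Thom construction for the submanifolds gives a map $\theta\colon M\to\Theta$, where $\Theta$ is a product of Thom spaces of tautological bundles over Grassmannians. The subring generated by the classes (ii) and (iii) is $(\gamma,\theta)^*H^*(Y_1\times\Theta)$.

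Let $Y_2$ be the double of a regular neighborhood of $\Theta$ in a Euclidean space of dimension greater than $2n$. It is a closed smooth manifold containing $\Theta$, with a retraction $r\colon Y_2\to\Theta$. After a homotopy of $r$, the preimages of the zero sections are submanifolds of $Y_2$. Since $\dim Y_2>2n$, we can also represent the finitely many elements of $\NN_m(Y_2)$, $m\leq n$, by submanifolds. Put all these submanifolds in general position. By Theorem 2.10 of \cite{ak1}, $Y_2$ has a model in which they are all nonsingular algebraic subsets. On this model $r^*H^*(\Theta)$ consists of algebraic classes, and $\NN_m(Y_2)$ is algebraic for $m\leq n$.

Let $Y=Y_1\times Y_2$, and let $f\colon M\to Y$ be a smooth map homotopic to $(\gamma,\theta)$. Its bordism class is algebraic by the K\"unneth formula. Since $r$ is a retraction, we have
$$f^*H^*(Y)=(\gamma,\theta)^*H^*(Y_1\times\Theta)=f^*H^*_\alg(Y).$$
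So $A(f)=A$, and Theorem \ref{main} gives a model with $H^*_\alg(X)\subset A$. Conversely, the classes (i) are algebraic on any model, and $f^*H^*_\alg(Y)\subset H^*_\alg(X)$ because $f$ is homotopic to a regular map.
\end{proof}

\begin{Rm}
By Theorem \ref{exact}, a subring generated by $H^n(M)$ and the Stiefel--Whitney classes of some vector bundles is the ring of algebraic classes of a model if and only if it contains the Stiefel--Whitney classes of $M$. For submanifolds, the classes (iii) cannot in general be replaced by the fundamental classes alone. The reason is that $H^*_\alg(X)$ is stable under Steenrod operations, while the ring generated by the classes of bundles and submanifolds need not be \cite{b}. We do not determine which classes are algebraic on {\it some} model, so we do not obtain a list of all possible rings $H^*_\alg(X)$. However, Theorem \ref{main} realizes $A(f)$ exactly whenever $f\colon M\to Y$ has algebraic bordism class and $f^*H^*(Y)=f^*H^*_\alg(Y)$.
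\end{Rm}

\begin{thebibliography}{99999}

\bibitem[AK1]{ak1} S.~Akbulut and H.~King, A relative Nash theorem, Trans. Amer. Math. Soc. 267 (1981), 465--481.

\bibitem[AK2]{ak2} S.~Akbulut and H.~King, Topology of real algebraic sets, MSRI Publications 25, Springer, 1992.

\bibitem[BD]{bd} R.~Benedetti and M.~Ded\`o, Counterexamples to representing homology classes by real algebraic subvarieties up to homeomorphism, Compositio Math. 53 (1984), 143--151.

\bibitem[BT]{bt} R.~Benedetti and A.~Tognoli, On real algebraic vector bundles, Bull. Sci. Math. 104 (1980), 89--112.

\bibitem[B]{b} O.~Benoist, Steenrod operations and algebraic classes, arXiv:2209.03685.

\bibitem[BW]{bw} O.~Benoist and O.~Wittenberg, On the integral Hodge conjecture for real varieties, I, Invent. Math. 222 (2020), 1--77.

\bibitem[BCR]{bcr} J.~Bochnak, M.~Coste and M.-F.~Roy, Real algebraic geometry, Springer, 1998.

\bibitem[BK1]{bk1} J.~Bochnak and W.~Kucharz, Algebraic models of smooth manifolds, Invent. Math. 97 (1989), 585--611.

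\bibitem[BK2]{bk2} J.~Bochnak and W.~Kucharz, Algebraic cycles and approximation theorems in real algebraic geometry, Trans. Amer. Math. Soc. 337 (1993), 463--472.

\bibitem[CF]{cf} P.~Conner and E.~Floyd, Differentiable periodic maps, Springer, 1964.

\bibitem[C]{cx} D.~Cox, The \'etale homotopy type of varieties over $\R$, Proc. Amer. Math. Soc. 76 (1979), 17--22.

\bibitem[FL]{fl} W.~Fulton and R.~Lazarsfeld, Connectivity and its applications in algebraic geometry, Lecture Notes in Math. 862 (1981), 26--92.

\bibitem[G]{g} O.~Gabber, Affine analog of the proper base change theorem, Israel J. Math. 87 (1994), 325--335.

\bibitem[H]{h} H.~Hironaka, Resolution of singularities of an algebraic variety over a field of characteristic zero, Ann. of Math. 79 (1964), 109--326.

\bibitem[Ko]{ko} J.~Koll\'ar, in: Trento examples, Classification of irregular varieties, Lecture Notes in Math. 1515 (1992), 134--139.

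\bibitem[K1]{k1} W.~Kucharz, Algebraic cycles and algebraic models of smooth manifolds, J. Algebraic Geom. 11 (2002), 101--127.

\bibitem[K2]{k2} W.~Kucharz, Algebraic equivalence of cycles and algebraic models of smooth manifolds, Compositio Math. 140 (2004), 501--510.

\bibitem[K3]{k3} W.~Kucharz, Cycles on algebraic models of smooth manifolds, J. Eur. Math. Soc. 11 (2009), 393--405.

\bibitem[KK]{kk} W.~Kucharz and K.~Kurdyka, Algebraicity of cycles on smooth manifolds, Selecta Math. 17 (2011), 855--878.

\bibitem[N]{n} J.~Nash, Real algebraic manifolds, Ann. of Math. 56 (1952), 405--421.

\bibitem[S]{s} J.-P.~Serre, Cohomologie modulo 2 des complexes d'Eilenberg--MacLane, Comment. Math. Helv. 27 (1953), 198--232.

\bibitem[SGA]{sga} M.~Artin, A.~Grothendieck and J.-L.~Verdier, Th\'eorie des topos et cohomologie \'etale des sch\'emas (SGA 4), Tome 3, Lecture Notes in Math. 305, Springer, 1973.

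\bibitem[T]{t} A.~Tognoli, Su una congettura di Nash, Ann. Scuola Norm. Sup. Pisa 27 (1973), 167--185.

\end{thebibliography}
\end{document}
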